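\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\Len}{\mathcal{L}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Infinite geodesics on closed Riemannian manifolds of low regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed simply connected manifold of dimension $n\ge2$, $n\neq4$, carries a Riemannian metric, of class $C^{1,\alpha}$ for all $\alpha<1/2$, whose locally minimizing curves have uniformly bounded length. Thus the question of Perelman and Petrunin on infinite geodesics has a negative answer without curvature bounds, even when the metric measure boundary vanishes. On surfaces the exponent is sharp: for $\alpha>1/2$, almost every direction is tangent to an infinite geodesic.
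\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study \emph{infinite geodesics} on closed Riemannian manifolds whose metric tensor is continuously differentiable but obeys no curvature bound. Manifolds are smooth, connected and of dimension at least two. Only the metric is allowed to be rough. Our terminology is that of metric geometry.

\begin{definition}
A curve $\gamma:I\to(M,g)$ is \emph{minimizing} if $d(\gamma(s),\gamma(t))=|s-t|$ for all $s,t\in I$. It is a \emph{geodesic} if it is minimizing near each point of $I$. A geodesic is \emph{infinite} if the interval $I$ is unbounded.
\end{definition}

If $g$ is $C^1$, every geodesic is $C^2$ and solves the geodesic equation, see \cite[Section 2.1]{SS}. On a closed manifold this equation has a global solution for each initial velocity, by Peano's theorem. If $g$ is $C^{1,1}$, these solutions are locally minimizing \cite{Min}, so that all geodesics extend forever. Hartman and Wintner \cite{HW} found that this can fail below $C^{1,1}$: for the metric
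\begin{equation}\label{eq:HW}
\mathrm{d}x^2+(1-|x|^\lambda)\,\mathrm{d}y^2,\qquad 1<\lambda<2,
\end{equation}
the axis $\{x=0\}$ solves the equation but minimizes on no interval. See \cite{FPR} for recent Finsler examples. In \eqref{eq:HW} a single curve is lost. The problem we address is whether a closed manifold must retain any infinite geodesic at all.

For Alexandrov spaces without boundary, the existence of infinite geodesics was asked by Perelman and Petrunin \cite{PP}. It is delicate already for convex surfaces: on a Baire typical one, most points are interior to no geodesic \cite{Za} and there is no closed geodesic \cite{Gr}. Kapovitch, Lytchak and Petrunin \cite{KLP} proved that almost every direction of an Alexandrov space is tangent to an infinite geodesic, provided that
\begin{equation}\label{eq:mm}
\frac1r\Big(1-\frac{\vol(B_r(\cdot))}{\omega_nr^n}\Big)\vol\rightharpoonup0\qquad\text{as }r\downarrow0 .
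\end{equation}
When \eqref{eq:mm} holds, the \emph{metric measure boundary} is said to vanish. They verified \eqref{eq:mm} for convex hypersurfaces and in dimension two. Bru\`e, Mondino and Semola \cite{BMS} verified it for all noncollapsed $\mathrm{RCD}$ spaces without boundary, which settled the Alexandrov case. In \cite[Section 8]{KLP} it is asked whether the metric measure boundary can also be used to study the geodesic flow of \emph{almost Riemannian} spaces. This class has no curvature bound and includes $C^1$ Riemannian manifolds.

Our main result is that, without curvature bounds and outside dimension four, only the fundamental group forces an infinite geodesic to exist.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold of dimension $n\neq4$. The following are equivalent:
\begin{itemize}
\item[(i)] $M$ is simply connected;
\item[(ii)] $M$ carries a Riemannian metric, of class $C^{1,\alpha}$ for every $\alpha<1/2$, whose geodesics have uniformly bounded length;
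\item[(iii)] $M$ carries a continuous Riemannian metric with no infinite geodesic.
\end{itemize}
In dimension four, \textup{(ii)} holds whenever $M$ has a Morse function with no critical point of index one.
\end{theorem}

We know of no earlier example of a closed Riemannian manifold without infinite geodesics, even with a merely continuous metric. The existence of closed geodesics is a different matter: typical convex surfaces have none, and yet almost all of their directions are tangent to infinite geodesics.

On spheres the metric can be taken almost round. Let $z\in[-\pi/2,\pi/2]$ denote the latitude on the unit sphere $S^k\subset\R^{k+1}$.

\begin{theorem}\label{thm:sphere}
Let $k\ge2$, $\alpha\in(0,1/2)$ and $\eps>0$. There is a metric on $S^k$, of class $C^{1,\alpha'}$ for every $\alpha'<1/2$, which is smooth off the equator, round outside $\{0<z<\eps\}$, $\eps$-close to the round metric in $C^{1,\alpha}$, and such that:
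\begin{itemize}
\item[(a)] every geodesic has length at most $3\pi+\eps$;
\item[(b)] for each $z_1>0$, a geodesic with both endpoints in $\{z\ge z_1\}$ is contained in $\{z\ge z_1\}$.
\end{itemize}
\end{theorem}

Let $g$ be a $C^{1,\alpha}$ metric on a closed manifold. Composing a chart with a polynomial map of degree two, we can arrange that $g_{ij}=\delta_{ij}$ and $\partial g_{ij}=0$ at a given point. After a dilation by $1/r$ we get
\begin{equation}\label{eq:normal}
\|g_{ij}-\delta_{ij}\|_{C^{1,\alpha}(B_{10})}\le Cr^{1+\alpha},
\end{equation}
uniformly in the point and over sets of metrics bounded in $C^{1,\alpha}$ and uniformly positive definite. Hence $\vol(B_r(p))=\omega_nr^n(1+O(r^{1+\alpha}))$ uniformly in $p$, and \eqref{eq:mm} holds. Together with the Nash--Kuiper embedding theorem \cite{Ku}, this gives the following.

\begin{corollary}
For every $n\ge2$ there is a $C^1$ embedded sphere in $\R^{n+1}$ which has vanishing metric measure boundary and no infinite geodesic.
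\end{corollary}

So the criterion of \cite{KLP} does not extend to almost Riemannian spaces. Our last result shows that the exponent $1/2$ cannot be raised on surfaces.

\begin{theorem}\label{thm:above}
Let $g$ be a $C^{1,\alpha}$ metric on a closed $n$-manifold, with $1-1/n<\alpha<1$. Then almost every unit vector is the initial velocity of a geodesic defined on all of $\R$.
\end{theorem}

We do not decide the range $1/2\le\alpha\le1-1/n$, which for surfaces is the single value $1/2$. Nor do we decide the case of simply connected four-manifolds on which every Morse function has a critical point of index one.

\subsection*{Outline of proof}

There are three ingredients:
\begin{itemize}
\item[(1)] a perturbation near the equator which prevents geodesics from traversing the round southern hemisphere, see Lemma \ref{lem:layers};
\item[(2)] a conformal metric which places such a hemisphere in each handle of $M$, see Lemma \ref{lem:box};
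\item[(3)] an averaging estimate along Lipschitz families of curves, see Lemma \ref{lem:average}.
\end{itemize}
The first gives Theorem \ref{thm:sphere}, the second leads from there to Theorem \ref{thm:main}, and the third gives Theorem \ref{thm:above}.

\subsubsection*{An absorbing hemisphere}
Just north of the equator we insert a layer of thickness $d$, oscillating with wavelength $d/m$ and amplitude about $m^{-3/2}$. For large $m$ it is small in $C^{1,\alpha}$ if $\alpha<1/2$. By stationary phase it changes the length of a crossing curve by about $d/m^2$ times the cosine of a phase. With suitable constants, this outweighs the cost of shifting the curve by a wavelength. A minimizing curve must therefore cross the layer with a prescribed phase.

A geodesic entering the southern hemisphere leaves it at the antipodal point. With two layers at each end we obtain four phase conditions. We choose the signs so that these are incompatible, in the pattern familiar from the Clauser--Horne--Shimony--Holt inequality \cite{CHSH}. The hemisphere itself is never changed, so the construction can be repeated ever closer to the equator. Curves lying in the equator are removed as in \eqref{eq:HW}.

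\subsubsection*{From spheres to handles}
Away from the critical points of a Morse function, the classical conformal change by its exponential makes the level sets convex. In a handle of index $k\ge2$ we use a warped product over the sphere of Theorem \ref{thm:sphere}. A geodesic cannot run through such a handle along its core, so it is forced to reach a higher level.

\subsubsection*{Above the critical exponent}
As in \cite{KLP}, it is enough to show that the Liouville measure lost over a time $r$ is $o(r)$. By \eqref{eq:normal} this becomes a perturbative estimate. We prove it by gaining almost half a derivative on integrating along trajectories. This gain is the velocity averaging effect of \cite{GLPS}. It was applied to trajectories by Champagnat and Jabin \cite{CJ}, who constructed the flow of Newton's equation for forces in $H^{3/4}$. We also borrow the device of averaging along translates of a fixed curve from \cite{Da,CG}, and an induction on scales with a constant loss per step as in \cite{Gu}.

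\section{Handles and absorbing hemispheres}\label{sec:handles}

Here we deduce Theorem \ref{thm:main} from Theorem \ref{thm:sphere}.

Clearly (ii) implies (iii). If $M$ is not simply connected, a shortest noncontractible closed curve exists for any continuous metric, and it is a closed geodesic. So (iii) implies (i).

A closed simply connected manifold of dimension $n\neq4$ has a Morse function with no critical point of index one. For $n=2,3$ it is a sphere, by Perelman's theorem when $n=3$, see \cite{MT}. For $n\ge5$, apply \cite[Theorem 8.1]{Mi} to the complement of a ball. It remains to construct a metric as in (ii) from such a Morse function $F_0$, in any dimension.

\subsection{Choice of the metric}
Multiply $F_0$ by a large constant. Then the critical points $q$ of index $k=k(q)\ge2$ have pairwise disjoint charts $\{|x|<10,\ |w|<10\}\subset\R^k\times\R^{n-k}$ in which $F_0=c_q-|x|^2+|w|^2$.

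Let $\varphi(x)$ be a smooth radial function which vanishes for $|x|\le4$, has positive radial derivative for $|x|>4$, is at most $1/4$ for $|x|\le5$, and equals $|x|^2$ for $|x|\ge8$. Let $\theta(w)\in[0,1]$ be smooth, equal to $1$ for $|w|\le2$ and to $0$ for $|w|\ge3$. Define $F$ by
\[
F=c_q+|w|^2-\theta(w)\varphi(x)-(1-\theta(w))|x|^2
\]
in each chart, and by $F=F_0$ elsewhere. The radial derivative of $F$ in $x$ vanishes only if $x=0$, or if $\theta(w)=1$ and $|x|\le4$. In both cases $\partial_wF=2w$. So the critical set of $F$ consists of nondegenerate minima and of the cores $\{|x|\le4,\ w=0\}$. We set
\[
B_q:=\{|x|\le5,\ |w|\le1\},\qquad V_q:=\{|x|<9/2,\ |w|<1/2\}.
\]

Identify $\R^k$ with $S^k$ minus the north pole by stereographic projection, so that $Y:=\sin z=(|x|^2-1)/(|x|^2+1)$. Let $g_k$ be a metric given by Theorem \ref{thm:sphere} with $\eps=1/2$. It is round on $\{|x|\ge2\}$, and there $\Hess Y=-Yg_k$. Using a partition of unity, choose a metric $g_0$ on $M$, of class $C^{1,\alpha}$ for all $\alpha<1/2$, which equals $g_k+|\mathrm{d}w|^2$ near each $B_q$. For $\lambda>0$ put
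\[
G:=e^{2\lambda F},\qquad g:=Gg_0 .
\]
In this section gradients, norms and covariant derivatives refer to $g_0$. The formula for a conformal change gives
\[
\Hess_gG=2\lambda G\big(\Hess_{g_0}F+\lambda|\nabla F|^2g_0\big).
\]
We fix $\lambda$ so large that $\Hess_gG$ is positive definite on a neighbourhood of the compact set $M\setminus\bigcup_qV_q$. The geodesics of $g$ satisfy $G|\dot\gamma|^2=1$ and $D_t(G\dot\gamma)=\lambda\nabla F$. In $B_q$, writing $\gamma=(x,w)$, this reads
\begin{equation}\label{eq:box}
D_t(G\dot x)=-\lambda\nabla\varphi,\qquad \tfrac{\mathrm{d}}{\mathrm{d}t}(G\dot w)=2\lambda w .
\end{equation}

\begin{lemma}\label{lem:box}
There is $T>0$ such that every geodesic $\gamma:[a,b]\to B_q$ has length less than $T$. If $|x|=5$ at both endpoints, then $|x|=5$ along all of $\gamma$.
\end{lemma}

\begin{proof}
Let $J$ be a component of $\{t:|x(t)|<4\}$. On $J$ the quantity $G|\dot x|$ is constant by \eqref{eq:box}. So $x|_J$ is either constant or has nowhere vanishing speed. In the second case it is a reparametrized geodesic of $g_k$. Indeed, suppose that $x$ is not a shortest curve on a short interval on which $\gamma$ is minimizing. Replace it there by a shorter curve in $\{|x|<4\}$ with the same endpoints, run with speed $\kappa|\dot x|$ for a constant $\kappa<1$, and keep $w$. Since $G$ depends only on $w$ in this region, this shortens $\gamma$, a contradiction.

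By Theorem \ref{thm:sphere}(b), applied to compact subarcs, we cannot have $|x|=4$ at both ends of $J$. Hence $J$ contains $a$ or $b$. Thus there are at most two such components, and $J':=\{t:|x(t)|\ge4\}$ is an interval, possibly empty.

By \eqref{eq:box}, and since $\varphi$ and $Y$ both increase with $|x|$,
\begin{equation}\label{eq:convex}
\tfrac{\mathrm{d}}{\mathrm{d}t}(G\,w\cdot\dot w)\ge G|\dot w|^2\quad\text{on }[a,b],
\qquad
\tfrac{\mathrm{d}}{\mathrm{d}t}(G\dot Y)\le-GY|\dot x|^2\quad\text{on }J'.
\end{equation}
The two differentiated quantities are bounded, and $Y\ge1/2$ on $J'$. So $\int_a^bG|\dot w|^2$ and $\int_{J'}G|\dot x|^2$ are bounded independently of $\gamma$. On each $J$ we have $G|\dot x|^2\le G^{1/2}|\dot x|$, and the integral of the right hand side is bounded by Theorem \ref{thm:sphere}(a). Since $G(|\dot x|^2+|\dot w|^2)=1$, this bounds $b-a$.

If $|x|=5$ at both endpoints, then $J'=[a,b]$. By \eqref{eq:convex}, $G\dot Y$ is nonincreasing, so $Y$ attains its minimum at an endpoint. This proves the last assertion.
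\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Take $T$ valid for all $q$. We claim that there is $c>0$ such that every geodesic $\gamma:[-T,T]\to M$ satisfies
\begin{equation}\label{eq:climb}
\max_{[-T,T]}G\circ\gamma\ge G(\gamma(0))+c .
\end{equation}
If $\gamma(0)\notin\bigcup_qV_q$, then $(G\circ\gamma)''$ has a uniform positive lower bound on a uniform interval around $0$, and \eqref{eq:climb} follows.

Suppose that $\gamma(0)\in V_q$, and let $I$ be the component of $\gamma^{-1}(B_q)$ containing $0$. By Lemma \ref{lem:box}, both endpoints of $I$ are mapped to $\partial B_q$, and they do not both have $|x|=5$. If $k=n$ this is impossible, so the case does not occur. Otherwise $|w|=1$ at one endpoint. There $F\ge c_q+3/4$, while $F(\gamma(0))\le c_q+1/4$. This proves \eqref{eq:climb}.

Now consider a geodesic of length $2jT$. Starting at its midpoint and applying \eqref{eq:climb} $j$ times, we get $jc\le\max G-\min G$. Hence the lengths of geodesics are bounded. \qed

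\section{Geodesics on the perturbed sphere}\label{sec:sphere}

We now reduce Theorem \ref{thm:sphere} to a statement about a single smooth perturbation.

A \emph{crossing} is a half great circle $\sigma:[0,\pi]\to\{z\le0\}$ with endpoints on the equator and not contained in it. Let $g$ be round on $\{z\le0\}$, and let $\delta\in(0,1]$. We call $\sigma$ \emph{$\delta$-extendable} if it extends to a curve on $[-\delta,\pi+\delta]$ which is $g$-minimizing on $[-\delta,\delta]$ and on $[\pi-\delta,\pi+\delta]$.

For a point $c$ of the equator, choose orthonormal coordinates $(X_0,X',X_k)\in\R\times\R^{k-1}\times\R$ with $c=(1,0,0)$ and $X_k=\sin z$. For $\Sigma\in\mathbb{N}$, let $\mathcal{K}(c,\Sigma)$ be the set of crossings contained in one of the planes
\begin{equation}\label{eq:plane}
\operatorname{span}\{(1,x_0,0),\,(0,p,1)\},\qquad |x_0|\le1,\quad|p|\le\Sigma .
\end{equation}
These sets are compact, and countably many of them exhaust all crossings.

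\begin{lemma}[Perturbation lemma]\label{lem:layers}
Let $z_*\in(0,1)$ and let $g$ be a smooth metric on $S^k$ which is round on $\{z<z_*\}$. Fix $c,\Sigma,\delta$ as above and $\alpha<1/2$. Then there are functions $u\in C_c^\infty(\{0<z<z_*\})$, with arbitrarily small $C^{1,\alpha}$ norm, such that no crossing in $\mathcal{K}(c,\Sigma)$ is $\delta$-extendable for $g+u\,\mathrm{d}z^2$.
\end{lemma}

This lemma is proved in Section \ref{sec:layers}.

\subsection{Excursions in the northern hemisphere}
Fix $\eta\in(0,1/10)$. We call a metric \emph{admissible} if it has the form
\[
g=(1+u)\,\mathrm{d}z^2+f(z)^2g_{S^{k-1}},\qquad f(z)=\cos z-\beta(z),
\]
where $u:S^k\to\R$ and $\beta$ are $C^1$, vanish outside $\{0<z<\eta\}$, and satisfy
\[
|u|+|\partial_zu|\le\eta,\qquad 0\le\beta\le\eta,\qquad \beta'\ge-\eta\sin z\quad\text{for }z\ge0 .
\]

\begin{lemma}\label{lem:north}
Let $\gamma$ be a geodesic of an admissible metric, and let $J$ be an interval on which $z>0$. Then $|J|\le\pi/(1-2\eta)$, and $z$ has no local minimum in the interior of $J$. If $z=0$ at an endpoint of $J$ in the domain of $\gamma$, then $\dot z\neq0$ there.
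\end{lemma}

\begin{proof}
Put $A=1+u$, $Y=\sin z$ and $P=A\dot Y$. Away from the poles the geodesic equation gives
\[
\frac{\mathrm{d}}{\mathrm{d}t}(A\dot z)=\frac12\,\partial_zu\;\dot z^2+\frac{f'}{f}\,(1-A\dot z^2).
\]
For $0\le z<\pi/2$ we have $f'/f\le-(1-\eta)\tan z$. In the band $\{0\le z\le\eta\}$ we have $\dot z^2\le2P^2$, and outside it $\dot P=-Y$. It follows that on $J$
\begin{equation}\label{eq:P}
\dot P\le-(1-\eta)Y+\eta P^2 .
\end{equation}
Therefore $\rho:=P/Y$ satisfies
\[
\dot\rho\le-(1-\eta)+\eta Y\rho^2-\rho^2/A\le-(1-2\eta)(1+\rho^2).
\]
So $\arctan\rho$ decreases at rate at least $1-2\eta$. This gives the first two assertions.

Suppose that $z=0$ at the right endpoint of $J$. Then $P<0$ at some earlier time of $J$, and hence at all later times of $J$. By \eqref{eq:P}, $(-1/P)'\le\eta$ at those times. So $P$ stays away from zero up to the endpoint. The left endpoint is treated by reversing time.
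\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}
Choose $\eta<\eps$ with $\pi/(1-2\eta)\le\pi+\eps$. We construct an admissible metric with all of the following countably many properties, where $1/\delta\in\mathbb{N}$ and the sets $\mathcal{K}(c,\Sigma)$ range over a countable exhausting family:
\begin{itemize}
\item[(A)] no crossing in $\mathcal{K}(c,\Sigma)$ is $\delta$-extendable;
\item[(E)] no great circle arc of length $\delta$ in the equator is minimizing.
\end{itemize}

\textbf{Step 1.} Each single property is open in the $C^0$ topology, among continuous metrics that are round on $\{z\le0\}$. Indeed, uniform convergence of metrics implies uniform convergence of distances. So a sequence of curves violating the property has a subsequence converging to a curve that violates it for the limit metric.

\smallskip
\textbf{Step 2.} Suppose that a smooth admissible metric is round on $\{z<z_*\}$. Then each single property can be achieved by a smooth change of $u$ or $\beta$, compactly supported in $\{0<z<z_*\}$ and arbitrarily small in $C^{1,\alpha'}$, for any given $\alpha'<1/2$. For (A) this is Lemma \ref{lem:layers}.

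For (E), choose $B\in C_c^\infty((0,\infty))$ with $B\ge0$, $B(1)=10/\delta^2$ and $B'(s)\ge-\eta s/2$. Add $t^2B(z/t)$ to $\beta$. As $t\downarrow0$ its $C^{1,\alpha'}$ norm tends to zero, and for small $t$ the metric stays admissible. Given an equatorial arc of length $\delta$, lift its middle third to latitude $t$ and interpolate $z$ linearly on the other two thirds. The new curve has length at most
\[
\frac{2\delta}3\sqrt{1+\frac{9t^2}{\delta^2}}+\frac\delta3\Big(1-\frac{10t^2}{\delta^2}\Big)\le\delta-\frac{t^2}{3\delta}<\delta .
\]

\textbf{Step 3.} Enumerate the properties, and choose $\alpha\le\alpha_j\uparrow1/2$. Starting from the round metric, achieve the $j$-th property by Step 2, with $z_*\le\min\{\eta,1/j\}$ lying below the supports of all previous perturbations. Take the $j$-th perturbation of $C^{1,\alpha_j}$ norm less than $2^{-j}\eps_j$. Here $\eps_j$ is decreasing, small compared with $\eta$, and small compared with the neighbourhoods given by Step 1 for the first $j-1$ properties. The supports are disjoint and accumulate only at the equator. So the limit is an admissible metric with all the properties, and with the regularity and closeness required in the theorem.

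\smallskip
\textbf{Step 4.} Let $\gamma:I\to S^k$ be a nonconstant geodesic of this metric. A geodesic contained in the equator is a great circle arc, so (E) shows that $\{t:z\ne0\}$ is not empty. Call its components northern or southern according to the sign of $z$. Southern components are great circle arcs of length at most $\pi$.

At an endpoint of a component that is interior to $I$ we have $\dot z\ne0$. This is clear for southern components, and follows from Lemma \ref{lem:north} for northern ones. So a component of the other kind begins there. A southern component with both endpoints interior to $I$ would be a crossing that is $\delta$-extendable for small $\delta$, contradicting (A).

Hence $\gamma$ consists of at most one northern component, with at most one southern component on each side. Now (a) and (b) follow from Lemma \ref{lem:north}. \qed

\section{Oscillating layers and refocusing}\label{sec:layers}

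This section contains the proof of Lemma \ref{lem:layers}. Constants $c_0,C>0$ depend only on $k$ and $\Sigma$. We use three parameters, chosen in this order: a large $R\ge4$, a small $\ell>0$, and a large $m$. The symbol $o(1)$ refers to $m\to\infty$ and is uniform over $\mathcal{K}(c,\Sigma)$.

\subsection{The perturbation}
On each of the two hemispheres $U^\pm=\{\pm X_0>0\}$ we use the gnomonic coordinates
\[
x=X'/X_0\in\R^{k-1},\qquad y=X_k/|X_0| .
\]
The round metric and the latitude, $\tan z=y/\sqrt{1+|x|^2}$, have the same expressions in both charts. Great circles are straight lines. The great circle in the plane \eqref{eq:plane} is
\begin{equation}\label{eq:lines}
x=x_0+py\quad\text{in }U^+,\qquad\qquad x=x_0-py\quad\text{in }U^- .
\end{equation}

Fix $\chi\in C_c^\infty((1,2))$ equal to $1$ on $[5/4,7/4]$. Put $\kappa=8(\Sigma+1)$ and
\[
a(s):=\chi(s)\,e^{im\kappa(s-3/2)^2/2},\qquad A(\tau):=\int_\R a(s)e^{im\tau s}\di s .
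\]
By van der Corput's lemma and stationary phase \cite[Chapter VIII]{St},
\begin{gather}
\Big|\int_0^ta(s)e^{im\tau s}\di s\Big|\le Cm^{-1/2}\qquad\text{for all }t,\tau,\label{eq:vdc}\\
m^{1/2}|A(\tau)|=\sqrt{2\pi/\kappa}+o(1)\qquad\text{uniformly for }|\tau|\le\Sigma+1.\label{eq:sp}
\end{gather}
For $d>0$ define the \emph{layer}
\[
w_d(x,y):=\re\big(e^{imx_1/d}\,a(y/d)\big),
\]
which is supported in $\{d<y<2d\}$. Let $\zeta(x)$ be a smooth compactly supported function with $0\le\zeta\le1$, equal to $1$ on $\{|x|\le3\}$. We set
\begin{equation}\label{eq:u}
u:=\lambda\,\zeta(x)\,(w_\ell\pm w_{\ell/R})\quad\text{on }U^\pm,\qquad \lambda:=R^{-1/2}m^{-3/2},
\end{equation}
and $u=0$ on $\{X_0=0\}$. Derivatives of $u$ of order $j$ are at most $C(R,\ell,j)\,m^{j-3/2}$. By interpolation,
\[
\|u\|_{C^{1,\alpha}}\le C(R,\ell)\,m^{\alpha-1/2}=o(1).
\]

We take $\ell$ so small that $2R\ell<\min\{z_*,1\}$, and that the parts $\{|y|\le2R\ell\}$ of the lines \eqref{eq:lines} lie in $\{|x|<2\}$ and have length less than $\delta$. We also require $R\ell$ to be below the threshold in \eqref{eq:second} below.

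Consider Lipschitz graphs $y\mapsto x(y)$, $|y|\le\tau\le R\ell$, with $|x|\le3$ and $|x'|\le\Sigma+2$. Their round length is $\Len_0(x)=\int L(y,x,x')\di y$, where $L$ is smooth and uniformly convex in $x'$. Affine functions $\Lambda$ are extremals. So if $\tau$ is small in terms of $k$ and $\Sigma$, Taylor's formula and the Poincar\'e inequality give
\begin{equation}\label{eq:second}
c_0\|\xi'\|_{L^2}^2\le\Len_0(\Lambda+\xi)-\Len_0(\Lambda)\le C\|\xi'\|_{L^2}^2
\end{equation}
whenever $\Lambda$ and $\Lambda+\xi$ are such graphs and $\xi(\pm\tau)=0$. The length for the metric $g+u\,\mathrm{d}z^2$ is
\begin{equation}\label{eq:length}
\Len(x)=\Len_0(x)+\int u\,b(y,x,x')\di y+O\Big(\int u^2\di y\Big),
\end{equation}
where $b=(\mathrm{d}z/\mathrm{d}y)^2/(2L)$ is a smooth function of $(y,x,x')$, and $b(0,\cdot,\cdot)\ge c_0$.

\begin{lemma}\label{lem:toll}
Let $x$ be such a graph, let $2d\le\tau$ and $|q|\le\Sigma+1$. Put $\Theta:=\frac md\int_0^{2d}|x'-q|\di y$. Then
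\[
\lambda\int w_d\,b\di y=\frac{d}{R^{1/2}m^2}\Big[b(0,x(0),q)\,m^{1/2}\re\big(e^{imx_1(0)/d}A(q_1)\big)+O(d+\Theta)\Big].
\]
\end{lemma}

\begin{proof}
Replacing $b(y,x,x')$ by $\bar b(y):=b(y,x(0)+qy,q)$ changes $\int w_d\,b\di y$ by at most $Cd\Theta/m$. The resulting integral is the real part of
\[
e^{imx_1(0)/d}\int_0^{2d}a(y/d)\,e^{imq_1y/d}\,\phi(y)\di y,\qquad
\phi(y):=\bar b(y)\,e^{im(x_1(y)-x_1(0)-q_1y)/d}.
\]
The total variation of $\phi$ on $[0,2d]$ is at most $C(d+\Theta)$. Integrating by parts and using \eqref{eq:vdc}, the last integral equals $d\,\phi(0)A(q_1)+O(dm^{-1/2}(d+\Theta))$. Multiplying by $\lambda$ gives the claim.
\end{proof}

\subsection{Minimizing curves have a prescribed phase}

\begin{lemma}\label{lem:phase}
Let $R$ and then $m$ be large enough. Let $\gamma$ be a minimizing curve of length $2\delta$ for $g+u\,\mathrm{d}z^2$. Suppose that its midpoint is $(x_0,0)$ in one of the charts $U^\pm$, and that one of its halves follows the line $x=x_0+py$, $y\le0$, where $|x_0|\le1$ and $|p|\le\Sigma$. Let $d\in\{\ell,\ell/R\}$, and let $s_d=\pm1$ be the sign of $w_d$ in \eqref{eq:u} in this chart. Then
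\[
Z:=-s_d\,e^{im(x_0)_1/d}A(p_1)\quad\text{satisfies}\quad Z\ne0,\quad|\arg Z|<\pi/4 .
\]
\end{lemma}

\begin{proof}
Put $\tau:=Rd$ and $E:=d/m^2$. The curve $\gamma$ solves the geodesic equation, and $\|u\|_{C^1}=o(1)$. So near its midpoint it is a graph $x(y)$, $|y|\le\tau$, with $\sup|x'-p|=o(1)$. On $\{|y|\le\tau,\ |x|\le3\}$ we have
\[
u=\lambda(s_dw_d+s'w_{d/R}),\qquad s'\in\{0,\pm1\}.
\]
The error term in \eqref{eq:length} is therefore $O(\lambda^2d)=O(E/R)$. Note also that $d\le1/R$.

Let $\Lambda$ be the affine function that agrees with $x$ at $\pm\tau$. Let $\bar p=p+o(1)$ be its slope, and put $D:=\|x'-\bar p\|_{L^2(-\tau,\tau)}$.

\smallskip
\emph{Lower bound for $\Len(x)$.} Since $x'=p$ on $[-\tau,0]$, we have $|p-\bar p|\le D/\sqrt\tau$. Hence
\[
\int_0^{2d'}|x'-p|\di y\le C\sqrt{d'}\,D\qquad\text{for }d'\le d .
\]
Apply Lemma \ref{lem:toll} with $q=p$, and write $b_0=b(0,x_0,p)$. For the layer $w_d$ we have $\Theta\le CD/\sqrt E$. Its contribution to \eqref{eq:length} is
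\[
-R^{-1/2}E\,b_0\,m^{1/2}\re Z+O\big(R^{-1/2}(Ed+\sqrt E\,D)\big).
\]
For the layer $w_{d/R}$ we have $\Theta\le C\sqrt R\,D/\sqrt E$. By \eqref{eq:vdc}, its whole contribution is $O(R^{-3/2}E+R^{-1}\sqrt E\,D)$. Using \eqref{eq:second} and $CR^{-1/2}\sqrt E\,D\le c_0D^2+C'E/R$, we obtain
\begin{equation}\label{eq:lower}
\Len(x)\ge\Len_0(\Lambda)-R^{-1/2}E\,b_0\,m^{1/2}\re Z-CE/R .
\end{equation}

\emph{A competitor.} Let $\psi$ equal $1$ on $[0,2d]$, vanish at $\pm\tau$, and be affine on the two remaining intervals. Put $\tilde x=\Lambda+t\psi e_1$, where $|t|\le\pi d/m$ is chosen so that
\[
s_d\,e^{im\tilde x_1(0)/d}A(\bar p_1)=-|A(\bar p_1)| .
\]
By \eqref{eq:second}, $\Len_0(\tilde x)-\Len_0(\Lambda)\le Ct^2/\tau\le CE/R$. Lemma \ref{lem:toll} applies to both layers with $q=\bar p$ and $\Theta=0$. It gives
\begin{equation}\label{eq:upper}
\Len(\tilde x)\le\Len_0(\Lambda)-R^{-1/2}E\,(b_0+o(1))\,m^{1/2}|A(\bar p_1)|+CE/R .
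\end{equation}

Since $\gamma$ is minimizing, $\Len(x)\le\Len(\tilde x)$. Comparing \eqref{eq:lower} with \eqref{eq:upper} and using \eqref{eq:sp}, we find $Z\neq0$ and
\[
\re Z\ge\big(1-CR^{-1/2}-o(1)\big)|Z| .
\]
The conclusion follows on taking first $R$ and then $m$ large.
\end{proof}

\subsection{Proof of Lemma \ref{lem:layers}}
Suppose that the crossing in the plane \eqref{eq:plane} is $\delta$-extendable. By \eqref{eq:lines}, Lemma \ref{lem:phase} applies at both of its endpoints, with the same $x_0$ and with slopes $p$ and $-p$. Put $\vartheta=m(x_0)_1/\ell$. The two layers at the two endpoints give the four nonzero numbers
\[
Z_1=-e^{i\vartheta}A(p_1),\quad Z_2=-e^{i\vartheta}A(-p_1),\quad Z_3=-e^{iR\vartheta}A(p_1),\quad Z_4=e^{iR\vartheta}A(-p_1).
\]
Each has argument in $(-\pi/4,\pi/4)$. So $Z_1\overline{Z_2}\,\overline{Z_3}Z_4$ is not a negative real number. But this product equals $-|A(p_1)|^2|A(-p_1)|^2$, a contradiction. \qed

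\section{Metrics above the critical exponent}\label{sec:above}

In this section $1-1/n<\alpha<1$. Theorem \ref{thm:above} follows from an estimate for smooth metrics in which only the $C^{1,\alpha}$ norm enters. Solutions of the geodesic equation may now have any constant speed.

\begin{proposition}\label{prop:loss}
There are $\eps_0,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $g$ be a smooth metric on $\R^n$, Euclidean outside $B_{10}$, with $\|g_{ij}-\delta_{ij}\|_{C^{1,\alpha}}\le\eps\le\eps_0$. Then, for all $(x_0,v_0)\in\overline B_1\times\overline B_2$ outside a set of Lebesgue measure at most $C\eps^2$, the solution of the geodesic equation on $[0,1]$ with these initial data is a shortest curve between its endpoints.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:above} given Proposition \ref{prop:loss}}
Take smooth metrics $g^i$, bounded in $C^{1,\alpha}$, with $g^i\to g$ in $C^1$. Identify their unit tangent bundles with that of $g$ by radial projection. The normalized Liouville measures $\mu^i$ then converge in total variation to the one of $g$, denoted $\mu$. Let $\gamma^i_v$ be the $g^i$-geodesic with initial velocity $v$.

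Use the coordinates \eqref{eq:normal} for $g^i$, and cut off $g^i_{jk}-\delta_{jk}$ outside $B_9$. For small $r$ this affects neither the curves in Proposition \ref{prop:loss} nor their shorter competitors, since all of these stay in $B_5$. If the curve with unit initial velocity $v$ is not shortest on $[0,1]$, the same holds for $tv$ with $1\le t\le3/2$. Covering $M$ by $Cr^{-n}$ balls of radius $r/2$, we obtain for small $r$, uniformly in $i$,
\begin{equation}\label{eq:loss}
\mu^i\{v:\ \gamma^i_v|_{[0,r]}\text{ is not minimizing}\}\le Cr^{2+2\alpha}\le Cr^2 .
\end{equation}

Given $\eta>0$, choose small $r_N>0$ with $\sum_NNr_N\le\eta$. Consider the intervals $[lr_N/2,\,lr_N/2+r_N]$, where $N\in\mathbb{N}$, $l\in\mathbb{Z}$ and $|l|\le2N/r_N$. Their interiors cover $\R$. Let $A^i$ be the set of $v$ for which $\gamma_v^i$ is minimizing on all of them. By \eqref{eq:loss} and the invariance of $\mu^i$ under the geodesic flow, $\mu^i(A^i)\ge1-C\eta$. Hence $\mu(\limsup_iA^i)\ge1-C\eta$.

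Let $v\in A^i$ for infinitely many $i$. The corresponding curves $\gamma^i_v$ have uniformly bounded acceleration in charts, so a subsequence converges in $C^1_{\mathrm{loc}}(\R)$. The limit has initial velocity $v$ and is $g$-minimizing on each of the intervals. It is therefore a geodesic defined on $\R$. Letting $\eta\downarrow0$ concludes the proof. \qed

\subsection{Averaging along Lipschitz families of curves}
Fix $\eta>0$ so small that, with $N:=n+\eta$,
\begin{equation}\label{eq:nu}
\nu':=\alpha-1+\frac{1-2\eta}{N}>0 .
\end{equation}
Then also $\nu:=\alpha-\frac12-\eta>0$. From now on constants depend only on $n$, $\alpha$ and $\eta$.

Let $0<h\le1$, and let $G$ be a bounded function on $\R^n$ with Fourier support in $\{|\xi|\le2/h\}$. For a curve $\gamma$ on an interval $I\subset[0,1]$ we set
\[
S_{\gamma}G(y):=\sup_{J\subset I}\Big|\int_JG(\gamma(s)+y)\di s\Big|,
\qquad
\|G\|_{\gamma,I}^2:=\int_{\R^n}\frac{S_{\gamma}G(y)^2}{(1+|y|/h)^N}\,\frac{\mathrm{d}y}{h^n},
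\]
where $J$ ranges over intervals. We omit $I$ when $I=[0,1]$. For a Lipschitz map $e:I\to\R^n$ put $|e|_*:=\sup|e|+\int_I|\dot e|$.

\begin{lemma}\label{lem:norm}
The following estimates hold:
\begin{itemize}
\item[(i)] $S_\gamma G(y)+h\,S_\gamma(\nabla G)(y)\le C(1+|y|/h)^{N/2}\|G\|_{\gamma,I}$;
\item[(ii)] $S_{\gamma+e}G(0)\le C(1+|e|_*/h)^{N/2+1}\|G\|_{\gamma,I}$;
\item[(iii)] $\|G\|_{\gamma+e,I}\le C_0\|G\|_{\gamma,I}$ if $|e|_*\le h$, for a constant $C_0\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $G=G*\phi_h$, where $\phi_h=h^{-n}\phi(\cdot/h)$ and $\phi$ is a fixed Schwartz function. Hence
\begin{equation}\label{eq:conv}
S_\gamma G+h\,S_\gamma(\nabla G)\le C\,k_h*S_\gamma G,\qquad k_h(y):=h^{-n}(1+|y|/h)^{-2N}.
\end{equation}
The Cauchy--Schwarz inequality gives (i). For $J=[t_1,t_2]$ and $T(t,y):=\int_{t_1}^tG(\gamma(s)+y)\di s$, the chain rule gives
\begin{equation}\label{eq:parts}
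\int_JG(\gamma+e)\di s=T(t_2,e(t_2))-\int_J\nabla_yT(s,e(s))\cdot\dot e(s)\di s .
\end{equation}
Together with (i) this proves (ii). If $|e|_*\le h$, then \eqref{eq:conv} and \eqref{eq:parts}, applied to translates of $\gamma$, give $S_{\gamma+e}G\le Ck_h*S_\gamma G$. Convolution with $k_h$ is bounded on our weighted $L^2$ space by Minkowski's inequality. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:average}
There is $\kappa>0$ with the following property. For $\mathbf z=(x_0,v_0)\in\R^{2n}$ let
\[
\gamma_{\mathbf z}(t)=x_0+tv_0+\int_0^te(s,\mathbf z)\di s,\qquad t\in[0,1],
\]
where $e$ is continuous, and $\kappa$-Lipschitz in $\mathbf z$. If $G\in L^2(\R^n)$ has Fourier support in $\{1/(2h)\le|\xi|\le2/h\}$, then
\[
\int_{\{|v_0|\le2\}}\|G\|_{\gamma_{\mathbf z}}^2\di\mathbf z\le Ch^{1-\eta}\|G\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Let $Q(w,\rho)$ be the supremum of $\int_{\{|v_0|\le\rho\}}\|G\|^2_{\gamma_{\mathbf z},I}\di\mathbf z$ over intervals $I\subset[0,1]$ of length $w$, and over $G$ as in the statement with $\|G\|_{L^2}\le1$. This class of functions is invariant under translations. The maps $x_0\mapsto\gamma_{\mathbf z}(s)$ are uniformly bi-Lipschitz, so the Cauchy--Schwarz inequality gives
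\begin{equation}\label{eq:base}
Q(w,\rho)\le C\rho^nw^2 .
\end{equation}
Let $K\ge2$ be an integer. We claim that, if $\kappa K$ is small enough and $w\ge Kh$, then
\begin{equation}\label{eq:step}
Q(w,\rho)\le C_1K(\log K)^2\,Q\big(w/K,\ \rho+C_1Kh/w\big),
\end{equation}
with $C_1$ independent of $K$.

Write $I=[a,a+w]$. The map $\mathbf z\mapsto(\gamma_{\mathbf z}(a),\dot\gamma_{\mathbf z}(a))$ is a small Lipschitz perturbation of a shear. So it is a uniformly bi-Lipschitz homeomorphism of $\R^{2n}$. Suppose that the images of $\mathbf z'$ and $\mathbf z$ differ by an element $(y,v)$ of the cell
\[
\mathcal{C}:=\{|y|\le Kh,\ |v|\le Kh/w\}.
\]
Then $|\mathbf z'-\mathbf z|\le CKh/w$. On $I$, the curve $\gamma_{\mathbf z'}$ differs from
\[
\gamma_{\mathbf z}^{y,v}(s):=\gamma_{\mathbf z}(s)+y+(s-a)v
\]
by at most $C\kappa Kh\le h$ in the norm $|\cdot|_*$. Apply Lemma \ref{lem:norm}(iii), integrate in $\mathbf z'$, and average over $\mathcal{C}$. Recall that $\|G\|^2_{\gamma,I}$ is an average, with bounded total weight, of $S_\gamma(\cdot)(0)^2$ over translates of $G$. So for \eqref{eq:step} it suffices to bound
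\begin{equation}\label{eq:goal}
\int_{\{|v_0|\le\rho+CKh/w\}}\frac1{|\mathcal{C}|}\int_{\mathcal{C}}S_{\gamma^{y,v}_{\mathbf z}}G(0)^2\di y\di v\di\mathbf z
\end{equation}
for every $G$ in our class.

Fix $\mathbf z$ and divide $I$ into $K$ equal intervals $I_i$, with left endpoints $a_i$. Put
\[
f_i(y,v):=\int_{I_i}G(\gamma_{\mathbf z}^{y,v}(s))\di s,\qquad
f_i^*(y,v):=\sup_{J\subset I_i}\Big|\int_JG(\gamma_{\mathbf z}^{y,v}(s))\di s\Big| .
\]
Let $\psi\ge0$ be a Schwartz function with $\psi\ge1$ on $B_1$ and with Fourier support in $B_{1/10}$. Let
\[
\Psi(y,v):=|\mathcal{C}|^{-1}\,\psi\Big(\frac y{Kh}\Big)\,\psi\Big(\frac{wv}{Kh}\Big).
\]
The Fourier support of $f_i$ consists of points $(\xi,(s-a)\xi)$ with $s\in I_i$ and $1/(2h)\le|\xi|\le2/h$. If two such points, with times $s$ and $s'$, differ by an element of the Fourier support of $\Psi$, then $|s-s'||\xi|\le w/(5Kh)$. This forces $|s-s'|<w/K$. Hence $f_i$ and $f_{i'}$ are orthogonal in $L^2(\Psi)$ when $|i-i'|\ge2$.

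The Rademacher--Menshov inequality states that the maximal partial sum of $K$ orthogonal functions has squared $L^2$ norm at most $C(\log K)^2$ times the sum of their squared norms. We apply it to even and odd indices separately. The two incomplete intervals at the ends of $J$ are bounded by the $f_i^*$. Thus the average over $\mathcal{C}$ in \eqref{eq:goal} is at most
\[
C(\log K)^2\sum_i\int(f_i^*)^2\,\Psi\di y\di v .
\]
By Lemma \ref{lem:norm}(ii), with $e(s)=(s-a_i)v$,
\[
f_i^*(y,v)\le C\Big(1+\frac{w|v|}{Kh}\Big)^{N/2+1}\,\big\|G(\,\cdot+y+(a_i-a)v)\big\|_{\gamma_{\mathbf z},I_i}.
\]
Integrating first in $\mathbf z$ and then against the rapidly decaying $\Psi$, we get \eqref{eq:step}.

Now fix $K$ with $C_1(\log K)^2\le K^\eta$, and then fix $\kappa$. Let $l\ge0$ be the least integer with $K^{-l}<Kh$, so that $K^l\le1/h$. Iterate \eqref{eq:step} $l$ times, starting from $(w,\rho)=(1,2)$. The increments of $\rho$ add up to at most $2C_1$. By \eqref{eq:base},
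\[
Q(1,2)\le CK^{(1+\eta)l}K^{-2l}\le CKh^{1-\eta}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:loss}}
Write the geodesic equation as $\ddot x=\Gamma(x)[\dot x,\dot x]$. Let $F$ be the array of all components of $\Gamma$ and of $\partial g$. It is supported in $\overline B_{10}$ and has $C^\alpha$ norm at most $C\eps$. Let $F=\sum_{j\ge0}F_j$ be its Littlewood--Paley decomposition, and put $h_j=2^{-j}$. Then
\begin{equation}\label{eq:LP}
\|F_j\|_{L^\infty}+\|F_j\|_{L^2}\le C\eps h_j^\alpha .
\end{equation}
The norms $\|F_j\|_\gamma$ are always taken with $h=h_j$.

Let $\Gamma_j$ be the corresponding pieces of $\Gamma$, and put $\Gamma^j=\sum_{i\le j}\Gamma_i$. For $\mathbf z\in Z_0:=\overline B_1\times\overline B_2$, let $x^j_{\mathbf z}$ solve $\ddot x=\Gamma^j(x)[\dot x,\dot x]$ on $[0,1]$ with initial data $\mathbf z$. We will fix a small constant $\theta>0$, and then $\eps_0$ much smaller than $\theta$. Define the compact sets
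\[
Z_j:=\big\{\mathbf z\in Z_{j-1}:\ \|F_j\|_{x^{j-1}_{\mathbf z}}\le\theta h_j^{1+\nu}\big\},\qquad j\ge1 .
\]
We call a curve $\gamma$ \emph{$j$-good} if $|\dot\gamma|\le3$, $|\ddot\gamma|\le1$, and $\|F_i\|_\gamma\le C_0\theta h_i^{1+\nu}$ for all $i\le j$. For small $\eps_0$, all the curves $x^j_{\mathbf z}$ are $0$-good. We write $\|\xi\|_{C^1}=\sup|\xi|+\sup|\dot\xi|$.

\smallskip
\textbf{Step 1.} If $\gamma$ is $j$-good and $D:=\|\xi\|_{C^1[0,t]}\le100h_j$, then
\begin{equation}\label{eq:stable}
\Big|\int_0^t\Big(\Gamma^j(\gamma+\xi)[\dot\gamma+\dot\xi,\dot\gamma+\dot\xi]-\Gamma^j(\gamma)[\dot\gamma,\dot\gamma]\Big)\di s\Big|\le C\theta D .
\end{equation}
Indeed, the terms containing $\dot\xi$ are at most $C\eps D$. For the others, put $T_i(s,y):=\int_0^s\Gamma_i(\gamma+y)[\dot\gamma,\dot\gamma]$. Since $\dot\gamma$ has bounded variation, Lemma \ref{lem:norm}(i) and an integration by parts give $|\nabla_yT_i|\le C\theta h_i^\nu$ for $|y|\le100h_i$. As in \eqref{eq:parts}, the $i$-th remaining term equals
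\[
T_i(t,\xi(t))-T_i(t,0)-\int_0^t\nabla_yT_i(s,\xi(s))\cdot\dot\xi(s)\di s .
\]
This is at most $C\theta h_i^\nu D$. Summing over $i\le j$ gives \eqref{eq:stable}.

\smallskip
\textbf{Step 2.} We show by induction that, for $j\ge1$ and $\mathbf z\in Z_j$, the curve $x_{\mathbf z}^j$ is $j$-good and
\begin{equation}\label{eq:close}
\|x^j_{\mathbf z}-x^{j-1}_{\mathbf z}\|_{C^1}\le C\theta h_j^{1+\nu}.
\end{equation}
By induction and the definition of $Z_j$, the curve $\gamma=x_{\mathbf z}^{j-1}$ is $j$-good. The difference $\xi=x_{\mathbf z}^j-\gamma$ has zero initial data. Its derivative $\dot\xi(t)$ is the integral in \eqref{eq:stable} plus $T_j(t,0)$, and $|T_j(t,0)|\le C\theta h_j^{1+\nu}$. So $D\le C\theta D+C\theta h_j^{1+\nu}$ as long as $D\le h_j$. For small $\theta$, continuity in $t$ gives \eqref{eq:close}.

Summing \eqref{eq:close}, we get $\|x^j_{\mathbf z}-x_{\mathbf z}^{i-1}\|_{C^1}\le h_i$ for $1\le i\le j$. By Lemma \ref{lem:norm}(iii) and the definition of $Z_i$, the curve $x_{\mathbf z}^j$ is $j$-good.

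\smallskip
\textbf{Step 3.} We estimate the measure of $Z_j\setminus Z_{j+1}$. Let $\mathbf z\ne\mathbf z'$ be in $Z_j$, and let $i\le j$ be the largest index with $|\mathbf z-\mathbf z'|\le10h_i$. Apply \eqref{eq:stable} with index $i$ to $\gamma=x^i_{\mathbf z}$ and $\xi=x^i_{\mathbf z'}-\gamma$. By continuity in $t$,
\[
\|\xi\|_{C^1}\le4|\mathbf z-\mathbf z'|,\qquad |\dot\xi(t)-\dot\xi(0)|\le C\theta|\mathbf z-\mathbf z'| .
\]
If $i<j$, then \eqref{eq:close} shows that passing from $x^i$ to $x^j$ changes the velocities by at most $C\theta h_{i+1}\le C\theta|\mathbf z-\mathbf z'|$. So $e(t,\mathbf z):=\dot x^j_{\mathbf z}(t)-v_0$ is $C\theta$-Lipschitz on $Z_j$, uniformly in $t$ and $j$.

Extend each component of $e$ to $\R^{2n}$ by McShane's formula. For small $\theta$, Lemma \ref{lem:average} applies. Together with \eqref{eq:LP} it gives
\[
\int_{Z_j}\|F_{j+1}\|_{x^j_{\mathbf z}}^2\di\mathbf z\le C\eps^2h_{j+1}^{2\alpha+1-\eta}.
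\]
Since $2(1+\nu)=2\alpha+1-2\eta$, Chebyshev's inequality yields $|Z_j\setminus Z_{j+1}|\le C\theta^{-2}\eps^2h_{j+1}^\eta$. So $Z_0\setminus\bigcap_jZ_j$ has measure at most $C\theta^{-2}\eps^2$.

\smallskip
\textbf{Step 4.} Let $\mathbf z\in\bigcap_jZ_j$. The curves $x^j_{\mathbf z}$ converge in $C^1$ to the solution $\gamma$ of the geodesic equation with data $\mathbf z$, and $\gamma$ is $j$-good for every $j$. We show that $\gamma$ minimizes energy.

Let $\Delta_j(y):=\sup_t|\int_0^t(F_j(\gamma+y)-F_j(\gamma))\di s|$. For $|y|\le h_j$, Lemma \ref{lem:norm}(i) gives $\Delta_j(y)\le C\theta h_j^\nu|y|$. For $|y|>h_j$, the same lemma and \eqref{eq:LP} give
\[
\Delta_j(y)\le C\theta\min\big\{h_j^{1+\nu}(|y|/h_j)^{N/2},\ h_j^\alpha\big\}\le C\theta h_j^{\nu'}|y| .
\]
In the last inequality we took the geometric mean with weights $2/N$ and $1-2/N$. By \eqref{eq:nu} we can sum over $j$. Since $\dot\gamma$ has bounded variation, the function
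\[
W(t,y):=\int_0^t\big(g(\gamma+y)-g(\gamma)-y\cdot\partial g(\gamma)\big)[\dot\gamma,\dot\gamma]\di s
\]
therefore satisfies $|\nabla_yW(t,y)|\le C\theta|y|$ for all $y\in\R^n$.

Let $\xi$ be Lipschitz with $\xi(0)=\xi(1)=0$, and write $\mathcal{E}(x)=\int_0^1g(x)[\dot x,\dot x]\di t$. The first variation of $\mathcal{E}$ at $\gamma$ vanishes, so
\[
\mathcal{E}(\gamma+\xi)-\mathcal{E}(\gamma)=\int_0^1\Big(g(\gamma+\xi)[\dot\xi,\dot\xi]+2\big(g(\gamma+\xi)-g(\gamma)\big)[\dot\gamma,\dot\xi]+\partial_tW(t,\xi)\Big)\di t .
\]
Since $W(t,0)=0$, the last term integrates to $-\int_0^1\nabla_yW(t,\xi)\cdot\dot\xi\di t$. Hence
\[
\mathcal{E}(\gamma+\xi)-\mathcal{E}(\gamma)\ge\frac12\int_0^1|\dot\xi|^2\di t-C\theta\int_0^1|\xi||\dot\xi|\di t\ge0
\]
for small $\theta$. Thus $\gamma$ minimizes energy, and hence length, among curves with its endpoints. \qed

\end{document}
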